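\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\cc}{\mathcal C}
\newcommand{\cu}{\mathcal U}
\newcommand{\cl}{\mathcal L}
\newcommand{\cj}{\mathcal J}
\newcommand{\cm}{\mathcal M}
\newcommand{\cn}{\mathcal N}
\newcommand{\dpr}[2]{\langle #1,#2\rangle}

\title[Hydroelastic solitary waves in deep water]{On the normalized solitary waves for the hydroelastic problem in deep water}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the two dimensional Euler equations for an infinitely deep fluid covered by a thin elastic sheet. We prove that this model has solitary waves, and that the waves we construct are spectrally stable.

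Such waves have been computed numerically, but the known existence theorems require finite depth. They are perturbations of a focusing NLS soliton, and in deep water the relevant NLS is defocusing. Our waves minimize the energy at a fixed momentum, which is not assumed to be small. The main difficulty is to keep the surface from touching itself. We overcome it by a scale invariant inequality for plane curves, which places an explicit energy barrier in front of any self-contact, together with an explicit trial surface below that barrier.
\end{abstract}

\maketitle

\section{Introduction}

We consider two dimensional irrotational motions of an ideal fluid of infinite depth, whose surface is covered by a thin elastic sheet. This is a standard model for waves under floating ice. We use the formulation of Plotnikov and Toland, \cite{PT}, and neglect the inertia of the sheet.

Denote the points of the plane by $(X,Y)$ and the fluid domain by $\Omega$. Its boundary $\Gamma$ is a curve $\gamma=x+iy$, parametrized by arclength $s$ from left to right. We write $\gamma'=e^{i\theta}$, so that $\kappa=\theta'$ is the curvature and $n=ie^{i\theta}$ is the outer normal. Scale gravity, density and flexural rigidity to one. The velocity potential $\phi$ and the normal velocity $v_n$ of the surface then satisfy
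\begin{equation}\label{euler}
\left\{
\begin{array}{ll}
\Delta\phi=0 & \text{in }\Omega(t),\quad \nabla\phi\to0\text{ at infinity},\\
v_n=\partial_n\phi & \text{on }\Gamma(t),\\
\phi_t+\frac12|\nabla\phi|^2+y+\kappa''+\frac12\kappa^3=0 & \text{on }\Gamma(t).
\end{array}
\right.
\end{equation}

Our interest is in the existence and the stability of solitary waves. Let $\psi$ be the bounded harmonic function in $\Omega$ with $\psi=y$ on $\Gamma$, and set $q=\partial_n(Y-\psi)$ on $\Gamma$. A wave traveling with speed $c$ has velocity field $c(\psi_Y,-\psi_X)$, and \eqref{euler} reduces to the profile equation
\begin{equation}\label{profile}
\kappa''+\frac12\kappa^3+y+\frac{c^2}{2}(q^2-1)=0 .
\end{equation}
By a \emph{solitary wave} we mean a non-flat solution of \eqref{profile} without self-intersections, with $\theta,y\in H^k(\R)$ for all $k$. Linear waves obey $c^2=k^{-1}+k^3$. Their least speed, and the wave number at which it occurs, are
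$$
c_*=2\cdot3^{-3/8}=1.3246\ldots,\qquad k_0=3^{-1/4}.
$$

\subsection{Previous results}

\subsubsection{The hydroelastic model}
Periodic waves are well studied, see Toland, \cite{T} and Akers, Ambrose and Sulon, \cite{AAS}. For solitary waves, the rigorous results concern small amplitudes and finite depth. Groves, Hewer and Wahl\'en, \cite{GHW} obtained such waves by minimizing the energy at a small fixed momentum. Ahmad and Groves, \cite{AG} constructed them by spatial dynamics. In both works the waves are modulations of the linear wave of least speed, with an envelope governed by a cubic NLS. This NLS has to be focusing, which restricts the depth.

In infinite depth the NLS is defocusing, as was shown by Guyenne and P\u ar\u au, \cite{GP}. Nevertheless, they computed solitary waves with $c<c_*$, whose amplitude stays away from zero, and they observed that some of them are stable. The same phenomenon had been found for a simpler model of the sheet by Milewski, Vanden-Broeck and Wang, \cite{MVW}. Further computations are in \cite{WVM}, \cite{GWV}. {\it To our knowledge, it has remained open whether \eqref{euler} has any solitary wave at all, since there is no small solution to perturb from.}

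\subsubsection{Normalized waves}
Our approach follows Posukhovskyi and Stefanov, \cite{PS}, who studied the Kawahara equation and fourth order NLS models. They minimize the energy with a quadratic conserved quantity held fixed. Compactness follows once the energy falls below the bound given by linear waves, and for the higher powers they obtain this for large values of the constraint. Moreover, the second variation at a minimizer is non-negative on a subspace of codimension one. From this they deduce spectral stability, without any information about a branch of solutions. Neither step requires the wave to be small, which is what we need here.

Two obstacles are specific to \eqref{euler}. A minimizing sequence of surfaces may develop a self-contact, and the momentum cannot be taken large, as that would favor such contacts. We thus have to exhibit a momentum which is large enough to beat the linear waves and small enough to exclude contact.

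\subsection{Main results}

\subsubsection{Existence}
Let $\cc$ be the set of arclength parametrized curves with $\theta\in H^1(\R)$ and $y\in L^2(\R)$. For $\gamma\in\cc$, introduce
$$
B=\int\kappa^2\,ds,\qquad G=\int y^2\cos\theta\,ds,\qquad \Lambda=\int(1-\cos\theta)\,ds,\qquad V=\frac{G+B}{2}.
$$
Here $V$ is the potential energy and $\Lambda$ is the excess length. The product $B\Lambda$ is invariant under dilations. We work in the class
$$
\cu=\{\gamma\in\cc:\ 0<B\Lambda<46\}.
$$
By Lemma \ref{le:emb} below, these curves have no self-intersections, so we may define
$$
T(\gamma)=\int_\Omega|\nabla\psi|^2\,dXdY .
$$

The horizontal momentum of a flow is $P=\int y\,\partial_s\phi\,ds$. By the Cauchy--Schwarz inequality and \eqref{conj} below, the least kinetic energy of a flow with surface $\gamma$ and momentum $P$ is $P^2/(2T)$. It is attained by the field $c(\psi_Y,-\psi_X)$ with $c=P/T$. This reduction is due to Buffoni, \cite{B}, see also \cite{GW}. It leads to the variational problem
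\begin{equation}\label{var}
\left\{
\begin{array}{l}
E_P(\gamma)=V(\gamma)+\dfrac{P^2}{2T(\gamma)}\to\min\\[2mm]
\gamma\in\cu .
\end{array}
\right.
\end{equation}
We call its solutions \emph{normalized waves}.

\begin{theorem}[Existence of solitary waves in deep water]\label{theo:ex}
Let $1.315\le\rho<c_*$. There is $P=P(\rho)\in(0,5.3]$ such that \eqref{var} has a solution, and the minimal value is $\rho P$. Every such solution $\gamma$ is a solitary wave, with speed
$$
0<c=\frac{P}{T(\gamma)}\le\rho<c_* .
$$
\end{theorem}

\noindent{\bf Remarks:}
\begin{itemize}
\item The number $\rho$ is the ratio of the energy of the wave to its momentum. Different values of $\rho$ therefore give different waves, and we obtain uncountably many.
\item The constants $46$, $1.315$ and $5.3$ are not optimal. The last two come from the trial surface in Section \ref{sec:trial}, whose energies are finite sums of explicit algebraic numbers, times $\pi$.
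\item We do not prove that the waves are graphs, symmetric or unique, nor that they depend continuously on $\rho$.
\end{itemize}

\subsubsection{Stability}
Spectral stability is understood in the sense of Definition \ref{defi} below.

\begin{theorem}[Stability of the normalized waves]\label{theo:st}
Every solution of \eqref{var}, and in particular every wave in Theorem \ref{theo:ex}, is a spectrally stable solution of \eqref{euler}.
\end{theorem}

\noindent{\bf Remarks:}
\begin{itemize}
\item This proves the existence of stable waves, as suggested by the simulations in \cite{GP}. In the absence of uniqueness, we cannot assert that our waves are the computed ones.
\item The stability theorems in \cite{PS} assume that a Vakhitov--Kolokolov quantity is non-zero. We need no such hypothesis, because we use the constrained positivity directly, in place of an index count.
\item Nonlinear stability is not addressed here.
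\end{itemize}

Section \ref{sec:2} contains two geometric lemmas and the linearized problem. In Section \ref{sec:3} we establish the energy barrier, present the trial surface and solve \eqref{var}. Section \ref{sec:4} is devoted to stability.

\section{Preliminaries}\label{sec:2}

Integrals without a specified domain are over $\R$. The pairing $\dpr{\cdot}{\cdot}$ is that of $L^2(ds)$.

\subsection{The kinetic energy}
Every $\gamma\in\cc$ is of class $C^{1,1/2}$ and satisfies
\begin{equation}\label{proper}
|x(s)-x(s')-(s-s')|\le\Lambda .
\end{equation}
Near both ends it is a graph of small slope. If it is injective, it bounds a $C^{1,1/2}$ domain $\Omega$ lying below it. By Schauder theory $\nabla\psi$ is H\"older continuous up to $\Gamma$, and by Hopf's lemma $q>0$. On $\Gamma$ we have
\begin{equation}\label{grad}
\psi_X=q\sin\theta,\qquad \psi_Y=1-q\cos\theta,\qquad \partial_n\psi=\cos\theta-q .
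\end{equation}
Dirichlet's principle states that
\begin{equation}\label{dir}
T(\gamma)=\inf\Big\{\int_\Omega|\nabla F|^2:\ F\in H^1(\Omega),\ F=y\text{ on }\Gamma\Big\}.
\end{equation}
If the boundary is moved with a compactly supported normal velocity $\zeta$, the boundary values of $\psi$ change at the rate $q\zeta$. Hadamard's formula and \eqref{grad} give
\begin{equation}\label{had}
\dot T=\int\big(|\nabla\psi|^2+2q\,\partial_n\psi\big)\zeta\,ds=\int(1-q^2)\zeta\,ds .
\end{equation}

Let $\cn$ be the Dirichlet--Neumann operator of $\Omega$. We write $[f,h]$ for the Dirichlet inner product of the harmonic extensions of $f$ and $h$. Thus $[f,h]=\dpr{f}{\cn h}$ and $T=[y,y]$. If $\tilde h$ is the harmonic conjugate of $h$, with the sign chosen so that $\partial_n\tilde h=h'$, then
\begin{equation}\label{conj}
\int fh'\,ds=[f,\tilde h],\qquad [\tilde h,\tilde h]=[h,h].
\end{equation}

\subsection{Two geometric lemmas}
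The first lemma is in the spirit of the embeddedness thresholds for closed elastic curves in \cite{MR}, \cite{MMR}. We give a direct proof, with a constant which is not sharp.

\begin{lemma}\label{le:emb}
If $\gamma\in\cc$ and $B\Lambda\le46$, then $|\theta|<4$ and $\gamma$ is injective.
\end{lemma}

\begin{proof}
Set $\Phi(\tau)=\int_0^{|\tau|}\sqrt{1-\cos\sigma}\,d\sigma$, which equals $2\sqrt2(1-\cos\frac\tau2)$ for $|\tau|\le2\pi$. By the Cauchy--Schwarz inequality,
$$
2\Phi(\|\theta\|_\infty)\le\int|\kappa|\sqrt{1-\cos\theta}\,ds\le\sqrt{46}<6.79 .
$$
Since $2\Phi(4)>8$, we get $|\theta|<4$.

Suppose that $\gamma$ is not injective. For $t\in[0,1]$, let $\gamma_t$ be a curve with tangent angle $t\theta$. As $\sigma\sin\sigma$ increases on $[0,2]$, we have $B\Lambda\le46$ for each $\gamma_t$.

Consider a loop, $\gamma_t(s_1)=\gamma_t(s_2)$. The angle varies by at least $\pi$ on $[s_1,s_2]$. Hence this interval meets the compact set $\{|\theta|\ge\pi/2\}$, and its length is bounded from below. Its length also equals $\int_{s_1}^{s_2}(1-\cos t\theta)ds\le\|\theta\|_2^2$. By compactness, there is a least $t>0$ for which $\gamma_t$ has a loop. For this $t$ all self-intersections are tangential, since a transversal one would persist for smaller $t$. We rename this curve $\gamma$ and take its shortest loop, which is simple. Denote its length by $\ell$ and its bending energy by $B_0$. The total turning $\theta(s_2)-\theta(s_1)$ is a multiple of $\pi$. It is not zero, because a simple closed $C^1$ curve turns by $\pm2\pi$.

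We claim that $\ell B_0>27$. If the turning is at least $2\pi$ in absolute value, then $\ell B_0\ge4\pi^2$. Otherwise, after a dilation, a rotation and possibly a reflection, the loop is parametrized by $[-\frac12,\frac12]$ and
$$
\theta=\pi s+w,\qquad w(-\tfrac12)=w(\tfrac12),\qquad \int_{-1/2}^{1/2}w\,ds=0 .
$$
With $N=\|w'\|_{L^2(-1/2,1/2)}$ we have $\ell B_0=\pi^2+N^2$. Since the loop is closed,
$$
0=\int_{-1/2}^{1/2}\cos(\pi s+w)\,ds\ge\frac2\pi-\int_{-1/2}^{1/2}w\sin\pi s\,ds-\frac12\int_{-1/2}^{1/2}w^2ds .
$$
The first integral on the right equals $\frac1\pi\int_{-1/2}^{1/2}w'(\cos\pi s-\frac2\pi)ds$. By the Cauchy--Schwarz and Wirtinger inequalities,
$$
\frac2\pi\le\frac N\pi\sqrt{\frac12-\frac4{\pi^2}}+\frac{N^2}{8\pi^2}.
$$
At $N=4.14$ the right side is below $0.623<2/\pi$. Thus $N>4.14$, and the claim follows.

Finally, $|\theta(s_1)|+|\theta(s_2)|\ge\pi$, and $\Phi$ is increasing on $[0,\infty)$ and convex on $[0,\pi]$. So the integral of $|\kappa|\sqrt{1-\cos\theta}$ outside the loop is at least $2\Phi(\pi/2)=4\sqrt2-4$. The loop contributes $\ell$ to $\Lambda$. Using the Cauchy--Schwarz inequality again,
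$$
\sqrt{B\Lambda}\ge4\sqrt2-4+\sqrt{\ell B_0}>6.85>\sqrt{46},
$$
which is a contradiction.
\end{proof}

The second lemma is a nonlinear version of $\|y'\|_2^2\le\|y\|_2\|y''\|_2$. It was suggested by the explicit folds of a compressed floating sheet found by Diamant and Witten, \cite{DW}, whose energy is $2\Lambda-\Lambda^3/48$.

\begin{lemma}\label{le:ineq}
Every non-flat $\gamma\in\cc$ satisfies
\begin{equation}\label{sharp}
G\ge\frac{4\Lambda^2}{B}-\frac{\Lambda^3}{24}.
\end{equation}
In addition, there is $\delta\ge\|y\|_\infty^2$ with $\frac23\delta^{3/2}\le2V+\frac12\delta\Lambda$.
\end{lemma}

\begin{proof}
Fix $a>0$ and set
$$
S=\sin\tfrac\theta2,\qquad C=\cos\tfrac\theta2,\qquad u=\kappa+ayC,\qquad Z=8C-ay^2 .
$$
Using $y'=2SC$, one checks that
$$
\kappa^2+a^2y^2\cos\theta=u^2+aZS^2-4a(yS)',\qquad Z'=-4Su .
$$
Note that $Z\to8$ at $\pm\infty$. Let $\delta=8-\inf Z\ge a\|y\|_\infty^2$. Then
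$$
u^2+a(Z-8+\delta)S^2\ge\frac{\sqrt a}{2}\sqrt{Z-8+\delta}\;|Z'| .
$$
The function $Z-8+\delta$ goes from $\delta$ to $0$ and back. Since $\Lambda=2\int S^2ds$, integration yields
\begin{equation}\label{bog}
B+a^2G\ge\frac23\sqrt a\,\delta^{3/2}+\frac a2(8-\delta)\Lambda .
\end{equation}
For $a=1$ this gives the second assertion. For any $a$, the right side of \eqref{bog} is at least $4a\Lambda-a^2\Lambda^3/24$, which is its minimum over $\delta\ge0$. The choice $a=B/(2\Lambda)$ gives \eqref{sharp}.
\end{proof}

\subsection{The linearized problem and spectral stability}
Let $\gamma$ be a solitary wave. In the moving frame, the fluid on $\Gamma$ has tangential velocity $-cq$. Displace the surface by $\zeta n$, and perturb the potential by a harmonic function with trace $\varphi$. To first order, $ds$ changes by $-\kappa\zeta\,ds$ and $\kappa$ changes by $\zeta''+\kappa^2\zeta$. By the Cauchy--Riemann equations, the normal derivative of $\log|\nabla(Y-\psi)|$ is $\kappa$. The linearization of \eqref{euler} is therefore
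$$
\zeta_t=\cn\varphi+c(q\zeta)',\qquad \varphi_t=cq\varphi'-\cm\zeta,
$$
where
$$
\cm\zeta=\zeta''''+\frac52(\kappa^2\zeta')'+\Big(4\kappa\kappa''+3(\kappa')^2+\frac32\kappa^4+\cos\theta+c^2q^2\kappa\Big)\zeta .
$$
For $U=(\zeta,\varphi)$, the corresponding eigenvalue problem is
\begin{equation}\label{eig}
\cj\cl U=\mu U,\qquad
\cj=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
\cl U=\begin{pmatrix}\cm\zeta-cq\varphi'\\ \cn\varphi+c(q\zeta)'\end{pmatrix}.
\end{equation}
The operator $\cl$ is symmetric on $H^4(\R)\times H^1(\R)$.

\begin{definition}\label{defi}
A solitary wave is spectrally stable if \eqref{eig} has no solution with $\Re\mu>0$ and $0\ne U\in H^4(\R)\times H^1(\R)$.
\end{definition}

Translation invariance provides an element of the kernel,
\begin{equation}\label{kernel}
\cl U_0=0,\qquad U_0=\big(\sin\theta,\ c(1-q\cos\theta)\big).
\end{equation}
Indeed, \eqref{grad} and the Cauchy--Riemann equations give $\cn(1-q\cos\theta)=-(q\sin\theta)'$. Also, by direct computation and the derivative of \eqref{profile},
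$$
\cm\sin\theta=\Big(\kappa'''+\frac32\kappa^2\kappa'+\sin\theta\Big)\cos\theta+c^2q^2\kappa\sin\theta=-c^2q\,(q\cos\theta)' .
$$

\section{Variational construction}\label{sec:3}

\subsection{Variational problem: the energy barrier}
We first show that curves of moderate energy stay away from the boundary of $\cu$.

\begin{corollary}\label{cor}
Let $\gamma\in\cc$ and $0<B\Lambda\le46$. Then $G>0$, and
\begin{itemize}
\item if $B\Lambda=46$, then $V>7.14$;
\item if $V\le7.14$, then $\|\theta\|_{H^1}^2+\|y\|_{L^2}^2\le CV$, with an absolute constant $C$.
\end{itemize}
\end{corollary}

\begin{proof}
By \eqref{sharp}, $G\ge2\Lambda^2/B>0$. If $B\Lambda=46$, then \eqref{sharp} and the arithmetic-geometric mean inequality give
$$
2V\ge\frac{46}{\Lambda}+\frac{25}{552}\Lambda^3\ge\frac43\sqrt{115}>14.28 .
$$
In general, $B,G\le2V$ and $\Lambda^2\le GB/2\le V^2/2$. Since $|\theta|<4$, we have $\|\theta\|_2^2\le C\Lambda$. If $V\le7.14$, the second assertion of Lemma \ref{le:ineq} bounds $\|y\|_\infty$. Finally, $\|y\|_2^2\le G+\|y\|_\infty^2\Lambda$.
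\end{proof}

\subsection{Non-triviality: a trial surface}\label{sec:trial}
Long packets of small linear waves have $E_P$ close to $c_*P$ at best. We need a surface which does better, with energy below the barrier.

\begin{lemma}\label{le:trial}
There is $\gamma\in\cu$ with $V(\gamma)<3.62$ and $T(\gamma)>4.21$. In particular,
$$
E_{5.3}(\gamma)<6.96<1.315\cdot5.3 .
$$
\end{lemma}

\begin{proof}
We define the surface by a conformal map. For $\alpha$ in the closed lower half-plane, let
$$
v=i\alpha,\qquad \omega=\frac1{1+v},\qquad \xi=2\omega-1,
$$
so that $\Re v\ge0$ and $|\xi|\le1$. Set
\begin{equation}\label{g}
g=\frac{(v+0.25)(v^2+0.5v+0.18)(v^2+1.65v+2.3)(v^2+4.6v+6.07)}{(v+1)^7}.
\end{equation}
All decimals in \eqref{g} are exact. The decimal expansions below are rounded values of exactly defined numbers.

Since $0.25+0.5+1.65+4.6=7$, we have $g=1+\omega^2r(\xi)$ with a polynomial $r$ of degree five. Expanding \eqref{g},
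$$
r=-0.20907-0.27197\xi-0.02637\xi^2+0.17479\xi^3+0.02581\xi^4-0.06495\xi^5 .
$$
In particular, $|g-1|\le0.774|\omega|^2$. Define the polynomial $H(\xi)=\sum_{j=0}^{13}h_j\xi^j$ by
$$
2H'=r\,(g+1),\qquad H(-1)=0,
$$
and let $z(\alpha)=\alpha+iH$. As $d\xi/d\alpha=-2i\omega^2$, we have $z'=g^2$. The image $\gamma_0$ of the real line belongs to $\cc$, with
$$
y=\Re H,\qquad \theta=2\arg g,\qquad ds=|g|^2d\alpha .
$$

{\it The bending energy.} Let $p=1/g$, regarded as a function of $v$. Write $p=1+\sum_{j=1}^7a_j/(v+v_j)$, where the $-v_j$ are the zeros of \eqref{g}. Thus the $v_j$ are
$$
0.25,\qquad 0.25\pm i\sqrt{0.1175},\qquad 0.825\pm i\sqrt{1.619375},\qquad 2.3\pm i\sqrt{0.78}.
$$
Integrating by parts, we obtain
$$
B=4\int\Big(\Im\frac{p_\alpha}{p}\Big)^2|p|^2d\alpha
=2\Re\int\Big(|p_\alpha|^2-\bar p\,\frac{p_\alpha^2}{p}\Big)d\alpha
=2\Re\int\bar p\,f\,d\alpha,\qquad f=p_{vv}+\frac{p_v^2}{p}.
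$$
The function $f$ is holomorphic for $\Re v\ge0$ and is $O(v^{-4})$. For real $\alpha$ we have $\bar p=1+\sum_ja_j/(v_j-v)$. By Cauchy's formula, $B=4\pi\sum_ja_jf(v_j)$. The real root and the three conjugate pairs contribute to this sum, in the order listed,
$$
0.3436,\qquad 0.4936,\qquad 0.0025,\qquad -0.0044 .
$$
Hence $B(\gamma_0)<3.35\pi$.

Next, $\Lambda=2\int(\Im g)^2d\alpha\le1.2\int|\omega|^4d\alpha=0.6\pi$. So $B\Lambda<21$ and $\gamma_0\in\cu$. By Lemma \ref{le:emb} and the argument principle, $z$ maps the lower half-plane conformally onto $\Omega$, and $\psi\circ z=\Re H$.

{\it The kinetic and gravitational energies.} The coefficients of $H$ are as follows.
$$
\begin{array}{c|rrrrrrr}
j&0&1&2&3&4&5&6\\ \hline
10^5h_j&-10858&-20361&-12341&605&5073&172&-1635\\[2mm]
j&7&8&9&10&11&12&13\\ \hline
10^5h_j&-59&227&94&-44&-28&5&4
\end{array}
$$
The Dirichlet integral is conformally invariant, so
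$$
T=\pi\sum_jjh_j^2,\qquad \sum_jjh_j^2=0.08399 .
$$
We have $dx=(1+|D|y)d\alpha$, where $|D|$ is the Dirichlet--Neumann operator of the half-plane. Write $H=(1+\xi)\sum_je_j\xi^j$, that is, $e_0=h_0$ and $e_j=h_j-e_{j-1}$. Passing to the unit circle, where $d\alpha=2|d\xi|/|1+\xi|^2$, we find
\begin{align*}
\int y^2d\alpha&=\frac12\int|H|^2d\alpha=2\pi\sum_je_j^2=0.04659\,\pi,\\
\int y^2|D|y\,d\alpha&=\pi\sum_{j,k\ge0}(j+k)h_jh_kh_{j+k}=-0.02376\,\pi .
\end{align*}
Therefore $T(\gamma_0)>0.0839\pi$ and $G(\gamma_0)<0.0229\pi$.

Let $\gamma$ be the dilation of $\gamma_0$ by the factor $4$. Then $\gamma\in\cu$ and
$$
V(\gamma)<\frac\pi2\Big(64\cdot0.0229+\frac{3.35}{4}\Big)<3.62,\qquad T(\gamma)>16\cdot0.0839\pi>4.21 .\qedhere
$$
\end{proof}

\subsection{Existence of the minimizer}
We use the following form of the concentration compactness principle of Lions, \cite{Lions}.

\begin{lemma}\label{le:cc}
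For every $c_1\in(0,c_*)$ there is $\epsilon>0$ with the following properties.
\begin{enumerate}
\item If $\gamma\in\cu$ and $\|\theta\|_\infty<\epsilon$, then $c_1^2T(\gamma)\le2V(\gamma)$.
\item Let $\gamma_m\in\cu$, $\|\theta_m\|_\infty\ge\epsilon$ and $V(\gamma_m)\to V_\infty\le7.1$. Then there are $\gamma^1,\dots,\gamma^J\in\cu$, $J\ge1$, such that along a subsequence
$$
V_r:=V_\infty-\sum_jV(\gamma^j)\ge0,\qquad
\limsup_mT(\gamma_m)\le\sum_jT(\gamma^j)+\frac{2V_r}{c_1^2}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\epsilon\in(0,1)$ so that $(1+\tan\epsilon+\tan^2\epsilon)\cos^{-5}\epsilon\le c_*^2/c_1^2$.

Suppose that, over an open set $O\subset\R$, the surface is a graph $Y=\eta(X)$ with $|\theta|<\epsilon$. Its potential energy there is
\begin{equation}\label{VO}
V_O\ge\frac{\cos^5\epsilon}{2}\int_O\big(\eta^2+(\eta'')^2\big)dX .
\end{equation}
For $f\in H^2(\R)$ vanishing outside $O$, let $F=f(X)e^{k_0(Y-\eta(X))}$. Since $3k_0^4=1$ and $c_*^2=4k_0^3$,
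$$
1+k^4-c_*^2\,\frac{k^2+k_0^2}{2k_0}=(k^2-k_0^2)^2\ge0 .
$$
By Plancherel's theorem,
\begin{equation}\label{ext}
\int_\Omega|\nabla F|^2=\int\frac{(f'-k_0\eta'f)^2+k_0^2f^2}{2k_0}\,dX
\le\frac{\cos^5\epsilon}{c_1^2}\int\big(f^2+(f'')^2\big)dX .
\end{equation}
Taking $O=\R$ and $f=\eta$ proves (1), in view of \eqref{dir}.

{\it The profiles.} By Corollary \ref{cor}, $\theta_m$ is bounded in $H^1$ and $y_m$ is bounded in $H^2$. Hence $\{|\theta_m|\ge\epsilon\}$ is covered by a bounded number of unit intervals. After passing to a subsequence and grouping them, we find points $s_m^1,\dots,s_m^J$ and a number $L_0$ such that:
\begin{itemize}
\item $|\theta_m(s_m^j)|\ge\epsilon$, and $|s_m^i-s_m^j|\to\infty$ for $i\ne j$;
\item $|\theta_m|<\epsilon$ at distance more than $L_0$ from these points.
\end{itemize}
Let $x_m^j=x_m(s_m^j)$. We may assume that $\gamma_m(\cdot+s_m^j)-x_m^j$ converges, in $C^1_{loc}$ and weakly in $H^2_{loc}$, to a non-flat curve $\gamma^j\in\cc$. By lower semicontinuity $B\Lambda\le46$ for $\gamma^j$, so it is injective and bounds a domain $\Omega^j$.

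Let $L$ be large, and let $O_m=\{X:|X-x_m^j|>L\text{ for all }j\}$. By \eqref{proper}, every point of $\gamma_m$ above $O_m$ has $|\theta_m|<\epsilon$. So $\gamma_m$ is a graph $Y=\eta_m(X)$ over $O_m$. Below, $o(1)$ denotes a quantity which vanishes when first $m\to\infty$ and then $L\to\infty$. By lower semicontinuity,
\begin{equation}\label{Vsplit}
V(\gamma_m)\ge\sum_jV(\gamma^j)+V_{O_m}(\gamma_m)-o(1).
\end{equation}
Thus $V_r\ge0$. Each $V(\gamma^j)$ is positive, hence at most $7.1$, and Corollary \ref{cor} shows that $\gamma^j\in\cu$.

{\it The bound on $T$.} Take $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Take $b\in C_c^\infty(\R)$ with $b(Y)=Y$ on an interval containing the ranges of all the $y_m$. Multiply an almost optimal function in \eqref{dir} for $\gamma^j$ by $\chi(X/L)$. The product differs from $\chi(X/L)b(Y)$ by an element of $H^1_0(\Omega^j)$. Hence there is $w^j\in C_c^\infty(\Omega^j)$, supported in $|X|<2L$, such that
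$$
F^j=\chi(X/L)b(Y)+w^j\qquad\text{satisfies}\qquad \int_{\Omega^j}|\nabla F^j|^2\le T(\gamma^j)+o(1).
$$
For large $m$, the translate of $w^j$ by $x_m^j$ is compactly supported in $\Omega_m$. The indicator functions of the translated domains converge a.e.\ to that of $\Omega^j$. Now set
$$
f_m=\Big(1-\sum_j\chi\Big(\frac{X-x_m^j}{L}\Big)\Big)\eta_m,\qquad
F_m=\sum_jF^j(X-x_m^j,Y)+f_m(X)e^{k_0(Y-\eta_m(X))}.
$$
Then $F_m=y_m$ on $\Gamma_m$, so $F_m$ is admissible in \eqref{dir}.

The summands of $F_m$ overlap only where $L\le|X-x_m^j|\le2L$. On these sets $\eta_m$ converges in $C^1$ to a tail of $\gamma^j$, so its $H^1$ norm there is $o(1)$. Consequently, the cross terms in $\int|\nabla F_m|^2$ are $o(1)$, and
$$
\int\big(f_m^2+(f_m'')^2\big)dX\le\int_{O_m}\big(\eta_m^2+(\eta_m'')^2\big)dX+o(1).
$$
By \eqref{VO} and \eqref{ext},
$$
T(\gamma_m)\le\sum_jT(\gamma^j)+\frac{2}{c_1^2}V_{O_m}(\gamma_m)+o(1).
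$$
Together with \eqref{Vsplit}, this proves (2).
\end{proof}

In \cite{PS}, splitting is ruled out by showing that the energy per unit mass is strictly decreasing. We achieve the same effect by choosing the least momentum at which a given energy per unit momentum is reached.

\begin{proposition}\label{prop:min}
Let $1.315\le\rho<c_*$ and
$$
P=\inf\{p>0:\ E_p(\gamma)\le\rho p\text{ for some }\gamma\in\cu\}.
$$
Then $0<P\le5.3$, and $\inf_\cu E_P=\rho P$ is attained. Every minimizer satisfies $P/T\le\rho$.
\end{proposition}

\begin{proof}
By Lemma \ref{le:trial}, $P\le5.3$. Take $p_m\to P$, $p_m\le5.3$, and $\gamma_m\in\cu$ with $E_{p_m}(\gamma_m)\le\rho p_m$. Then $V(\gamma_m)\le5.3\,c_*<7.1$.

Fix $c_1\in(\rho,c_*)$. Since $E_p\ge p\sqrt{2V/T}$, we have $2V(\gamma_m)\le\rho^2T(\gamma_m)$. By Lemma \ref{le:cc}(1), $\|\theta_m\|_\infty\ge\epsilon$. By Corollary \ref{cor}, $V(\gamma_m)$ is bounded away from zero, so $P>0$.

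Pass to a subsequence and apply Lemma \ref{le:cc}(2). Set
$$
T_r=\frac{2V_r}{c_1^2},\qquad \bar T=T_r+\sum_jT(\gamma^j),\qquad
P_j=\frac{PT(\gamma^j)}{\bar T},\qquad P_r=\frac{PT_r}{\bar T}.
$$
Then $P=P_r+\sum_jP_j$, and
$$
\rho P\ge V_\infty+\frac{P^2}{2\bar T}
=\sum_jE_{P_j}(\gamma^j)+\frac{T_r}{2}\Big(c_1^2+\frac{P^2}{\bar T^2}\Big)
\ge\sum_jE_{P_j}(\gamma^j)+c_1P_r .
$$
As $c_1>\rho$, there is $j$ with $E_{P_j}(\gamma^j)\le\rho P_j$. Since $0<P_j\le P$, the definition of $P$ forces $P_j=P$.

No $\gamma\in\cu$ has $E_P(\gamma)<\rho P$, because this inequality would persist for a smaller momentum. So $\gamma^j$ is a minimizer, and the minimum is $\rho P$. Finally, for any minimizer $\gamma$, the function $p\mapsto E_p(\gamma)-\rho p$ is positive for $0<p<P$ and vanishes at $P$. Its derivative at $P$, which is $P/T-\rho$, is therefore non-positive.
\end{proof}

\subsection{Euler--Lagrange equation}
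The next proposition completes the proof of Theorem \ref{theo:ex}.

\begin{proposition}\label{prop:EL}
Let $P>0$, let $\gamma$ solve \eqref{var}, and set $c=P/T(\gamma)$. Then $\gamma$ is a solitary wave of speed $c$. Moreover, for all real $\zeta\in H^4(\R)$,
\begin{equation}\label{second}
\dpr{\cm\zeta}{\zeta}-c^2[q\zeta,q\zeta]+\frac{c^2}{T}\dpr{1-q^2}{\zeta}^2\ge0 .
\end{equation}
\end{proposition}

\begin{proof}
The condition defining $\cu$ is open under smooth compactly supported deformations of the plane. So the first variation of $E_P$ vanishes, and it coincides with that of $V-\frac{c^2}{2}T$. By \eqref{had}, $\gamma$ solves \eqref{profile} weakly.

Locally, in rotated coordinates, $\gamma$ is the graph of a function $\eta\in H^2$, and the equation reads
$$
\Big(\frac{\eta''}{(1+(\eta')^2)^{5/2}}\Big)''+\frac52\Big(\frac{\eta'(\eta'')^2}{(1+(\eta')^2)^{7/2}}\Big)'=-y-\frac{c^2}{2}(q^2-1).
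$$
The right side is bounded and H\"older continuous. Integrating once shows that $\eta''\in W^{1,1}$. Repeating this, we find that $\eta''$ is $C^1$, and then that $\eta\in C^{4,1/2}$. Alternating Schauder estimates for $\psi$ with this equation gives $\gamma\in C^\infty$. The bounds are uniform along $\gamma$, since it is injective and has flat ends. So all derivatives of $\theta$ are bounded.

Suppose that $y\in H^k$, $k\ge2$. Local boundary estimates for $\psi$, squared and summed along $\Gamma$, give $\nabla\psi|_\Gamma\in H^{k-1}$, because $\nabla\psi\in L^2(\Omega)$. By \eqref{grad}, $q^2-1=|\nabla\psi|^2-2\psi_Y\in H^{k-1}$. Equation \eqref{profile} then raises the Sobolev regularity of $\kappa$, and hence that of $y$. Starting from $y\in H^2$ and $\kappa\in L^2$, we obtain $\theta,y\in H^k$ for all $k$. Thus $\gamma$ is a solitary wave.

Now let $\zeta\in C_c^\infty(\R)$ and consider the curves $\gamma+t\zeta n$. At $t=0$,
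$$
0\le\frac{d^2}{dt^2}E_P=\frac{d^2}{dt^2}\Big(V-\frac{c^2}{2}T\Big)+\frac{c^2}{T}\dot T^2 .
$$
Since \eqref{profile} holds at $t=0$, the first term on the right is the pairing of $\zeta$ with the $t$-derivative of the left side of \eqref{profile}. The function $Y-\psi$ vanishes on the moving boundary, so its $t$-derivative is the harmonic extension of $-q\zeta$. Hence $\dot q=\kappa q\zeta-\cn(q\zeta)$, and the derivative in question is $\cm\zeta-c^2q\,\cn(q\zeta)$. With \eqref{had}, this proves \eqref{second} for $\zeta\in C_c^\infty$. The general case follows by density.
\end{proof}

\section{Stability of the normalized waves}\label{sec:4}

Let $\gamma$ solve \eqref{var}. With $U_0$ as in \eqref{kernel}, the linearized momentum of $U=(\zeta,\varphi)$ is
$$
\ell(U)=\dpr{U}{\cj U_0}=c\int(1-q\cos\theta)\zeta\,ds-\int\varphi\sin\theta\,ds .
$$

\subsection{Positivity on a subspace of codimension one}
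The following is the counterpart of the property $\cl_+|_{\{\phi\}^\perp}\ge0$ in \cite{PS}.

\begin{lemma}\label{le:pos}
If $U\in H^4\times H^1$ and $\ell(U)=0$, then $\dpr{\cl U}{U}\ge0$.
\end{lemma}

\begin{proof}
As $\cl$ and $\ell$ are real, we may assume that $U$ is real. Let $h=\tilde\varphi-cq\zeta$, where $\tilde\varphi$ is the harmonic conjugate of $\varphi$. By \eqref{conj},
\begin{equation}\label{square}
\dpr{\cl U}{U}=\dpr{\cm\zeta}{\zeta}-2c[q\zeta,\tilde\varphi]+[\tilde\varphi,\tilde\varphi]
=\dpr{\cm\zeta}{\zeta}-c^2[q\zeta,q\zeta]+[h,h].
\end{equation}
Next, $-\int\varphi\sin\theta\,ds=\int y\varphi'\,ds=[y,\tilde\varphi]$. By \eqref{grad}, $[y,q\zeta]=\int(q\cos\theta-q^2)\zeta\,ds$. Therefore
$$
\ell(U)=c\dpr{1-q^2}{\zeta}+[y,h].
$$
If $\ell(U)=0$, the Cauchy--Schwarz inequality gives
$$
[h,h]\ge\frac{[y,h]^2}{[y,y]}=\frac{c^2}{T}\dpr{1-q^2}{\zeta}^2 .
$$
The claim now follows from \eqref{square} and \eqref{second}.
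\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{theo:st}}
We use a standard Krein signature argument, see for example \cite{KP}. Suppose that $\cj\cl U=\mu U$ with $\Re\mu>0$. Equivalently, $\cl U=-\mu\cj U$. By \eqref{kernel},
$$
0=\dpr{\cl U}{U_0}=\mu\,\ell(U),
$$
so $\ell(U)=0$. Furthermore, $\dpr{\cl U}{U}=-\mu\dpr{\cj U}{U}$. Here $\dpr{\cl U}{U}$ is real, while $\dpr{\cj U}{U}$ is purely imaginary. Since $\Re\mu\ne0$, both vanish.

Thus $U$ is a null vector of the Hermitian form $\dpr{\cl\,\cdot}{\cdot}$, which is non-negative on $\ker\ell$ by Lemma \ref{le:pos}. By the Cauchy--Schwarz inequality, $\dpr{\cl U}{W}=0$ for all $W\in\ker\ell$. It follows that $\cl U$ is a multiple of $\cj U_0$. Since $\cl U=-\mu\cj U$, the vector $U$ is a multiple of $U_0$. But then $\mu U=\cj\cl U=0$, so $U=0$. This proves Theorem \ref{theo:st}. \qed

\begin{thebibliography}{99}

\bibitem{AG} R. Ahmad, M. D. Groves, \emph{Spatial dynamics and solitary hydroelastic surface waves}, Water Waves {\bf 6} (2024).

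\bibitem{AAS} B. Akers, D. M. Ambrose, D. W. Sulon, \emph{Periodic traveling interfacial hydroelastic waves with or without mass}, Z. Angew. Math. Phys. {\bf 68} (2017).

\bibitem{B} B. Buffoni, \emph{Existence and conditional energetic stability of capillary-gravity solitary water waves by minimisation}, Arch. Ration. Mech. Anal. {\bf 173} (2004), p. 25--68.

\bibitem{DW} H. Diamant, T. A. Witten, \emph{Compression induced folding of a sheet: an integrable system}, Phys. Rev. Lett. {\bf 107} (2011), 164302.

\bibitem{GWV} T. Gao, Z. Wang, J.-M. Vanden-Broeck, \emph{New hydroelastic solitary waves in deep water and their dynamics}, J. Fluid Mech. {\bf 788} (2016), p. 469--491.

\bibitem{GHW} M. D. Groves, B. Hewer, E. Wahl\'en, \emph{Variational existence theory for hydroelastic solitary waves}, C. R. Math. Acad. Sci. Paris {\bf 354} (2016), p. 1078--1086.

\bibitem{GW} M. D. Groves, E. Wahl\'en, \emph{Existence and conditional energetic stability of solitary gravity-capillary water waves with constant vorticity}, Proc. Roy. Soc. Edinburgh Sect. A {\bf 145} (2015), p. 791--883.

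\bibitem{GP} P. Guyenne, E. I. P\u ar\u au, \emph{Computations of fully nonlinear hydroelastic solitary waves on deep water}, J. Fluid Mech. {\bf 713} (2012), p. 307--329.

\bibitem{KP} T. Kapitula, K. Promislow, \emph{Spectral and Dynamical Stability of Nonlinear Waves}, Applied Mathematical Sciences {\bf 185}, Springer, 2013.

\bibitem{Lions} P. L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The locally compact case, part 1}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 1} (1984), p. 109--145.

\bibitem{MVW} P. A. Milewski, J.-M. Vanden-Broeck, Z. Wang, \emph{Hydroelastic solitary waves in deep water}, J. Fluid Mech. {\bf 679} (2011), p. 628--640.

\bibitem{MMR} T. Miura, M. M\"uller, F. Rupp, \emph{Optimal thresholds for preserving embeddedness of elastic flows}, Amer. J. Math. {\bf 147} (2025).

\bibitem{MR} M. M\"uller, F. Rupp, \emph{A Li--Yau inequality for the 1-dimensional Willmore energy}, Adv. Calc. Var. {\bf 16} (2023), p. 337--362.

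\bibitem{PT} P. I. Plotnikov, J. F. Toland, \emph{Modelling nonlinear hydroelastic waves}, Philos. Trans. Roy. Soc. A {\bf 369} (2011), p. 2942--2956.

\bibitem{PS} I. Posukhovskyi, A. Stefanov, \emph{On the normalized ground states for the Kawahara equation and a fourth order NLS}, Discrete Contin. Dyn. Syst. {\bf 40} (2020), p. 4131--4162.

\bibitem{T} J. F. Toland, \emph{Steady periodic hydroelastic waves}, Arch. Ration. Mech. Anal. {\bf 189} (2008), p. 325--362.

\bibitem{WVM} Z. Wang, J.-M. Vanden-Broeck, P. A. Milewski, \emph{Two-dimensional flexural-gravity waves of finite amplitude in deep water}, IMA J. Appl. Math. {\bf 78} (2013), p. 750--761.

\end{thebibliography}
\end{document}
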